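\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Hyperplane arrangements and the Minkowski-Hlawka theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11H16, 11H31, 52C17, 52C35, 13A35}
\keywords{Admissible lattice, Star body, Lattice packing, Hyperplane arrangement, $F$-pure threshold}

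\begin{abstract}
\noindent The Minkowski-Hlawka theorem says that a set of volume less than one in $\R^n$ is missed by the nonzero points of some lattice of determinant one. In 1963, Schmidt raised the permitted volume to about $0.347\,n$ for large $n$. We raise it to $n-1$, for every $n\ge 2$ and every measurable set. For symmetric star bodies our bound is $2(n-1)\zeta(n)$, so the lattice packing density which Ball obtained for spheres is available for every centrally symmetric convex body. In $\R^3$ this density is $\zeta(3)/2>0.601$, improving Smith's bound of $0.538$. The proof reduces the problem to covering a torus by strips, and rules out such a covering with the $F$-pure threshold of a hyperplane arrangement.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:one}
Let $S\subseteq \R^n$ be a Lebesgue measurable set, with $n \ge 2$. In \cite{hl}, Hlawka proved an assertion of Minkowski: if the volume of $S$ is small enough, then some lattice of determinant one has no nonzero point in $S$. We call a lattice of determinant one {\em unimodular}, and a nonzero lattice vector {\em primitive} if it is not of the form $jv$ with $v$ in the lattice and $j\ge 2$ an integer. The set $S$ is {\em symmetric} if $S=-S$, and is a {\em star set} if $tS\subseteq S$ for $0<t\le 1$.

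\begin{defn}
A lattice $\Lambda$ is \textbf{admissible} for $S$ if $\Lambda\cap S\subseteq\{0\}$. The \textbf{critical determinant} $\Delta(S)$ is the infimum of the determinants of the admissible lattices. The \textbf{Minkowski-Hlawka constant} $Q_n$ is the largest $V$ such that every measurable subset of $\R^n$ of volume less than $V$ has an admissible unimodular lattice.
\end{defn}

The Minkowski-Hlawka theorem states that $Q_n\ge 1$, and that
\[
\vol(S)\ge 2\zeta(n)\Delta(S)
\]
for a symmetric star set. Siegel \cite{si} explained both bounds as mean values: on average, a unimodular lattice has $\vol(S)$ nonzero vectors and $\vol(S)/\zeta(n)$ primitive vectors in $S$.

\subsection{Beyond the mean value}
How far these bounds can be improved is a classical problem of the geometry of numbers; see \cite{gl}. In \cite{ro}, Rogers showed that $Q_n$ grows at least like $\sqrt n$. Schmidt obtained linear growth in \cite{sc1}, and in \cite{sc2} he proved that for large $n$
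\[
Q_n\ge n\log\sqrt2-O(1), \qquad \log\sqrt2=0.3465\ldots
\]
We know of no later improvement for general sets or general star sets.

More is known for the Euclidean ball. In \cite{ba}, Ball used Bang's lemma from the plank problem to show that it satisfies
\begin{equation}\label{ball}
\vol(S)\ge 2(n-1)\zeta(n)\Delta(S).
\end{equation}
For large $n$ this was improved by Venkatesh \cite{ve}, and Klartag \cite{kl} reached order $n^2$. All three arguments rely on Euclidean geometry. For a symmetric convex body $K$, the maximal density of a lattice packing is $\delta_L(K)=\vol(K)/2^n\Delta(K)$, so these are bounds for packing densities.

\begin{exm}\label{exm:table}
The densities corresponding to the Minkowski-Hlawka bound and to \eqref{ball} are as follows, rounded down.
\[
\begin{array}{l|cccc}
n & 3&4&5&6\\ \hline
\zeta(n)/2^{n-1} & 0.3005&0.1352&0.0648&0.0317\\
(n-1)\zeta(n)/2^{n-1} & 0.6010&0.4058&0.2592&0.1589
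\end{array}
\]
In $\R^3$, the best bound we know of for all symmetric convex bodies is $\delta_L(K)\ge 0.53835$, due to Smith \cite{sm}. So even for convex bodies in three-space, \eqref{ball} asks for more than was available.
\end{exm}

Does \eqref{ball} hold for every norm, or even for every symmetric star set? We show that it does, and that the shape of $S$ plays no role.

\begin{mainthm}
Let $n\ge 2$, and let $S\subseteq\R^n$ be a symmetric measurable set with $\vol(S)<2(n-1)\zeta(n)$. Then some unimodular lattice has no primitive vector in $S$.
\end{mainthm}

\begin{cor}\label{cor:main}
Let $n\ge 2$.
\begin{enumerate}
\item $Q_n\ge n-1$.
\item Every symmetric measurable star set in $\R^n$ satisfies \eqref{ball}.
\item Every symmetric convex body $K\subseteq\R^n$ has $\delta_L(K)\ge (n-1)\zeta(n)/2^{n-1}$.
\item Every convex body $K\subseteq \R^n$ has $\delta_L(K)\ge 2(n-1)\zeta(n)/\binom{2n}{n}$.
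\end{enumerate}
\end{cor}
\begin{proof}
For (1), suppose $\vol(S)<n-1$. The symmetric set $S^*=\bigcup_{j\ge1}j^{-1}(S\cup -S)$ has volume at most $2\zeta(n)\vol(S)$, and a lattice with no primitive vector in $S^*$ is admissible for $S$. For (2), a lattice with no primitive vector in a star set is admissible for it, so we apply the theorem to dilates of the set. Part (3) is a special case of (2). Finally, a lattice admissible for $K-K$ packs $K$, and $\vol(K-K)\le\binom{2n}{n}\vol(K)$ by Rogers-Shephard \cite{rs}. This gives (4).
\end{proof}

Part (1) multiplies Schmidt's leading constant by $2/\log 2=2.885\ldots$, and needs no assumption that $n$ is large. We do not determine the true order of growth of $Q_n$.

We look for the lattice in a family of sheared lattices parametrized by a torus of dimension $n-1$. Such families are classical in this subject; see Davenport-Rogers \cite{dr}. The parameters to be avoided form a union of strips, and the union bound succeeds when the strips have total measure less than one. In \S\ref{sec:two} we prove that strips with well spread directions cannot cover the torus until their total measure reaches its dimension. The theorem is deduced in \S\ref{sec:three}, where we also bound the proportion of good lattices when $n=3$.

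\section{Arrangements and strips on a torus}\label{sec:two}
Write $\T=\R/\Z$, and $|G|$ for the measure of $G\subseteq\T$. Fix nonzero vectors $a_1,\ldots,a_k\in\Z^d$, and let $\alpha_i(x)=a_i\cdot x$ be the associated linear forms. They define a central hyperplane arrangement over $\C$, and over $\F_p$ for all large primes $p$. For $J\subseteq[k]=\{1,\ldots,k\}$, let $\rank J$ be the dimension of the span of $\{a_i \mid i\in J\}$.

\begin{defn}
The {\em strip} with direction $a_i$ and base $G_i\subseteq\T$ is the set $\{\theta\in\T^d \mid a_i\cdot\theta\in G_i\}$. A vector $w\in\R_{\ge0}^k$ is {\em subcritical} if
\[
\sum_{i\in J}w_i<\rank J\quad\mbox{for every nonempty }J\subseteq[k].
\]
\end{defn}

For a power $q$ of a prime $p$, put $\m^{[q]}=\langle x_1^q,\ldots,x_d^q\rangle\subseteq\F_p[x_1,\ldots,x_d]$. The {\em top form} of a nonzero polynomial is its homogeneous part of highest degree. We need the following case of Alon's Combinatorial Nullstellensatz \cite{al}.

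\begin{lem}\label{null}
If a nonzero polynomial over $\F_p$ vanishes on $\F_p^d$, then its top form lies in $\m^{[p]}$.
\end{lem}
\begin{proof}
Repeatedly replace $x_j^p$ by $x_j$. This yields a polynomial of degree less than $p$ in each variable which vanishes on $\F_p^d$, hence is zero. Each replacement lowers the degree of the monomial involved, so a monomial of top degree outside $\m^{[p]}$ would keep its coefficient.
\end{proof}

Membership in $\m^{[p]}$ is controlled, for large $p$, by an integrability condition. Let $f\in\Z[x_1,\ldots,x_d]$ be nonzero with $f(0)=0$. Its {\em log canonical threshold} is
\[
\lct(f)=\sup\{c>0 \mid |f|^{-2c}\mbox{ is integrable near }0\in\C^d\}.
\]
If the reduction $f_p$ of $f$ modulo $p$ is nonzero, let $\nu(p^e)$ be the largest $r$ with $f_p^r\notin\m^{[p^e]}$. The {\em $F$-pure threshold} is $\fpt(f_p)=\lim_{e\to\infty}\nu(p^e)/p^e$. The next result is due to Musta\c{t}\u{a}-Takagi-Watanabe \cite[Theorem 3.4]{mtw}, who derive it from work of Hara-Yoshida \cite{hy}.

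\begin{thm}\label{limit}
With $f$ as above, $\lim_{p\to\infty}\fpt(f_p)=\lct(f)$.
\end{thm}

The log canonical threshold of an arrangement was computed by Musta\c{t}\u{a} \cite{mu}, and with multiplicities by Teitler \cite{te}. We only need a lower bound, which we derive in the next proof.

\begin{prop}\label{power}
Let $e_1,\ldots,e_k$ and $N$ be positive integers such that $w=(e_i/N)$ is subcritical, and let $f=\prod_i\alpha_i^{e_i}$. Then $f_p^{\lfloor p/N\rfloor}\notin\m^{[p]}$ for all sufficiently large primes $p$.
\end{prop}
\begin{proof}
By a theorem of Edmonds \cite{ed}, the vectors $v\ge0$ with $\sum_{i\in J}v_i\le\rank J$ for all $J$ are the convex combinations of the indicator vectors ${\bf 1}_I$ of the linearly independent sets $I\subseteq[k]$. Since $w$ is subcritical, we can write
\[
w=c\sum_I\lambda_I{\bf 1}_I,\qquad 0<c<1,\quad \lambda_I\ge0,\quad\sum_I\lambda_I=1.
\]
Choose $s$ with $1<s<1/c$. The inequality of arithmetic and geometric means gives
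\[
|f|^{-2s/N}=\prod_I\Big(\prod_{i\in I}|\alpha_i|^{-2sc}\Big)^{\lambda_I}
\le\sum_I\lambda_I\prod_{i\in I}|\alpha_i|^{-2sc}.
\]
The forms indexed by $I$ are part of a coordinate system on $\C^d$, and $sc<1$, so every summand is locally integrable. Hence $\lct(f)\ge s/N>1/N$, and Theorem~\ref{limit} shows that $\fpt(f_p)>1/N$ for large $p$.

Raising $f_p^{\nu(p)+1}\in\m^{[p]}$ to the power $p^{e-1}$ gives $\nu(p^e)<p^{e-1}(\nu(p)+1)$. Therefore $\nu(p)+1\ge p\cdot\fpt(f_p)>p/N$, so $\nu(p)\ge\lfloor p/N\rfloor$.
\end{proof}

\begin{thm}\label{cover}
Let $G_1,\ldots,G_k\subseteq\T$ be measurable sets such that $(|G_1|,\ldots,|G_k|)$ is subcritical. Then some $\theta\in\T^d$ satisfies $a_i\cdot\theta\notin G_i$ for all $i$.
\end{thm}
\begin{proof}
Suppose the strips cover $\T^d$. The inequalities in the hypothesis are strict, so we may enlarge the $G_i$ to open sets. By compactness of $\T^d$, we may then shrink each $G_i$ to a finite union of arcs and still have a covering. Choose a subcritical vector $(e_i/N)$ of positive rationals with $e_i/N>|G_i|$, and let $f=\prod_i\alpha_i^{e_i}$.

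For a prime $p$, set $B_i=\{b\in\F_p \mid b/p\in G_i\}$ and $m_i=\#B_i$. Then $m_i=|G_i|\,p+O(1)$. Take $p$ so large that $m_i\le e_i\lfloor p/N\rfloor$ for all $i$, no $\alpha_i$ vanishes modulo $p$, and Proposition~\ref{power} applies. Every point $x/p$ with $x\in\Z^d$ lies in a strip, so
\[
\Phi=\prod_{i=1}^k\prod_{b\in B_i}(\alpha_i-b)
\]
vanishes on $\F_p^d$. By Lemma~\ref{null}, its top form $\prod_i\alpha_i^{m_i}$ lies in $\m^{[p]}$. This form divides $f_p^{\lfloor p/N\rfloor}$, which contradicts Proposition~\ref{power}.
\end{proof}

\begin{exm}\label{braid}
The braid arrangement shows that the strict inequalities are needed. Put $x_0=0$, and take the forms $x_i-x_j$ for $0\le j<i\le d$, each with base $[-\frac1{d+1},\frac1{d+1}]$. Among $d+1$ points of $\T$, two are within $\frac1{d+1}$ of each other, so these strips cover $\T^d$. Their total measure is exactly $d$. A subset of rank $r<d$ has at most $\binom{r+1}2$ elements, hence total measure less than $r$. So only the inequality for $J=[k]$ fails, and it is an equality.
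\end{exm}

\begin{rmk}
For the forms $x$, $y$, $x+y$, the argument is the polynomial proof of the Cauchy-Davenport theorem given by Alon-Nathanson-Ruzsa \cite{anr}. There the required coefficient of the top form is a binomial coefficient. Proposition~\ref{power} supplies a nonzero coefficient for any arrangement without computing it. The directions must be fixed before $p$ is chosen: the $p+1$ lines through the origin cover $\F_p^2$ with total density only $1+1/p$.
\end{rmk}

\section{Admissible lattices}\label{sec:three}
Let $d=n-1$, and write $\R^n=\R^d\times\R$. For $\eta>0$ and $\theta\in\R^d$, define
\[
\Lambda(\eta,\theta)=\big\{\big(\eta c,\ \eta^{-d}(c\cdot\theta+b)\big) \mid c\in\Z^d,\ b\in\Z\big\}.
\]
This lattice is unimodular, and depends only on the class of $\theta$ in $\T^d$. Call a set {\em elementary} if it is a finite union of bounded open boxes with sides parallel to the axes.

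\begin{lem}\label{strips}
Let $S\subseteq\R^n$ be symmetric and elementary. For each sufficiently small $\eta$ there are a finite set $\A\subseteq\Z^d$ of pairwise nonparallel nonzero vectors, and finite unions of arcs $G_a\subseteq\T$ for $a\in\A$, with the following properties as $\eta\to0$.
\begin{enumerate}
\item $\Lambda(\eta,\theta)$ has a primitive vector in $S$ iff $a\cdot\theta\in G_a$ for some $a\in\A$.
\item $\sum_{a\in\A}|G_a|\le\frac{\vol(S)}{2\zeta(n)}+o(1)$.
\item $\sum_{a\in\A\cap W}|G_a|=O(\eta)$, uniformly over proper subspaces $W\subset\R^d$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $M$ with $S\subseteq[-M,M]^n$. For $u\in\R^d$, let $S_u=\{y\in\R \mid (u,y)\in S\}$, and let $h(u)$ be its length. Then $h$ is an even step function, bounded by $2M$ and supported in $[-M,M]^d$, with integral $\vol(S)$.

The primitive lattice vectors with $c=0$ are $\pm(0,\eta^{-d})$, and lie outside $S$ for small $\eta$. The others have $c=ja$, where $a\in\Z^d$ is primitive, $j\ge1$ and $\gcd(j,b)=1$. For a primitive $a$, let $G_a$ be the image in $\T$ of
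\[
\bigcup_{j\ge1}\ \bigcup_{\substack{0\le b<j\\ \gcd(j,b)=1}}\frac{\eta^dS_{\eta ja}-b}{j}.
\]
Changing $b$ by a multiple of $j$ does not change the image. So $a\cdot\theta\in G_a$ exactly when $S$ contains a primitive vector of $\Lambda(\eta,\theta)$ for which $c$ is a positive multiple of $a$. Only finitely many slices $S_{\eta c}$ are nonempty. Let $\A$ contain one vector from each pair $\pm a$ with $G_a\neq\emptyset$. As $S$ is symmetric, (1) holds.

With $\varphi$ denoting Euler's function,
\begin{equation}\label{mass}
|G_a|\le\eta^d\sum_{j\ge1}\frac{\varphi(j)}{j}\,h(\eta ja).
\end{equation}
Put $R(\delta)=\delta^d\sum_{c\in\Z^d\setminus \{0\}}h(\delta c)$. Summing \eqref{mass} over $\A$ and using $\varphi(j)/j=\sum_{e\mid j}\mu(e)/e$, where $\mu$ is the M\"obius function, we obtain
\[
\sum_{a\in\A}|G_a|\le\frac{\eta^d}{2}\sum_{c\ne0}h(\eta c)\sum_{e\mid\gcd(c)}\frac{\mu(e)}{e}
=\frac12\sum_{e\ge1}\frac{\mu(e)}{e^{n}}\,R(e\eta).
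\]
The Riemann sum $R(\delta)$ tends to $\vol(S)$ as $\delta\to0$. It vanishes for $\delta>M$ and is at most $2M(3M)^d$ otherwise. Since $\sum_e\mu(e)e^{-n}=1/\zeta(n)$, dominated convergence gives (2).

If $W$ is a proper subspace, some coordinate projection $\R^d\to\R^{d-1}$ is injective on $W$. Hence $W$ contains at most $(2M/\eta+1)^{d-1}$ integer vectors $c$ with $h(\eta c)\ne0$. By \eqref{mass}, the sum in (3) is at most $2M\eta(2M+\eta)^{d-1}$.
\end{proof}

We can now prove the theorem stated in the introduction.

\begin{thm}\label{main}
If $S\subseteq\R^n$ is symmetric and measurable, and $\vol(S)<2(n-1)\zeta(n)$, then some unimodular lattice has no primitive vector in $S$.
\end{thm}
\begin{proof}
First let $S$ be elementary, and apply Lemma~\ref{strips} with $\eta$ small. Let $J\subseteq\A$ be nonempty. If $\rank J<d$, then $\sum_{a\in J}|G_a|<1\le\rank J$ by (3). If $\rank J=d$, then $\sum_{a\in J}|G_a|<n-1=d$ by (2). So the measures are subcritical, and Theorem~\ref{cover} gives a point $\theta$ in none of the strips. By (1), $\Lambda(\eta,\theta)$ is the required lattice.

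For general $S$, choose a symmetric open set $U\supseteq S\cup\{0\}$ whose volume is still less than $2(n-1)\zeta(n)$. Write $U$ as an increasing union of symmetric elementary sets $U_j$, all containing a fixed cube centered at the origin. Let $\Lambda_j$ be a unimodular lattice with no primitive vector in $U_j$. Then $\Lambda_j$ has no nonzero vector in the cube. By Mahler's compactness theorem \cite{gl}, after passing to a subsequence we have $\Lambda_j=g_j\Z^n$ with $g_j\to g$ in $SL_n(\R)$.

Suppose $gv\in U$ for some primitive $v\in\Z^n$. Then $gv$ lies in one of the open sets $U_i$, so $g_jv\in U_i\subseteq U_j$ for large $j$, a contradiction. Thus $g\Z^n$ has no primitive vector in $U$.
\end{proof}

\subsection{Dimension three}
For arrangements of rank two, Theorem~\ref{limit} can be replaced by a differentiation argument of the kind used by R\'edei \cite{re} for lacunary polynomials and by Monsky \cite{mo} for syzygy gaps. This gives a second proof of Theorem~\ref{main} for $n=3$, and it also counts the uncovered points.

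\begin{lem}\label{plane}
Let $\alpha_1,\ldots,\alpha_k\in\F_p[x,y]$ be pairwise nonproportional linear forms, $k\ge2$, and let $B_i\subseteq\F_p$ have $m_i$ elements. Put $D=\sum_i m_i$. Suppose $t<p$ is a real number with $D+k\le2t$ and $m_i\le t$ for all $i$. Then the set
\[
Z=\{z\in\F_p^2 \mid \alpha_i(z)\notin B_i\mbox{ for all }i\}
\]
has at least $(p-t)^2$ elements.
\end{lem}
\begin{proof}
Let $\Phi=\prod_i\prod_{b\in B_i}(\alpha_i-b)$, with top form $F=\prod_i\alpha_i^{m_i}$, and let $I=\m^{[p]}:F$. If a nonzero polynomial $P$ vanishes on $Z$, then $P\Phi$ vanishes on $\F_p^2$, so the top form of $P$ lies in $I$ by Lemma~\ref{null}. The top forms of such polynomials span an ideal of colength $\#Z$. Therefore $\#Z\ge\dim\F_p[x,y]/I$.

We claim that $I$ contains no nonzero form $P$ of degree $u<p-t$. Otherwise
\[
PF=x^pg+y^ph,
\]
where $g$ and $h$ are forms of degree $e=D+u-p<p$, not both zero. Let $E=gh_x-g_xh$, where the subscript denotes a partial derivative. Then
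\[
g\,(PF)_x-g_x\,PF=y^pE,\qquad h\,(PF)_x-h_x\,PF=-x^pE.
\]
So $\alpha_i^{m_i-1}$ divides $E$ whenever $m_i\ge1$. If $E\ne0$, comparing degrees gives $D-k\le2e-1$. Hence $2u>2p-D-k\ge2(p-t)$, a contradiction.

If $E=0$, write $g=rg_0$ and $h=rh_0$ with $g_0,h_0$ coprime. Then $g_0(h_0)_x=(g_0)_xh_0$, which forces both derivatives to vanish. As $e<p$, both $g_0$ and $h_0$ are scalar multiples of the same power of $y$, so they are constants. Thus the $p$-th power of a linear form divides $PF$. This gives $u\ge p-\max_i m_i\ge p-t$, and the claim follows.

The algebra $\F_p[x,y]/\m^{[p]}$ has a perfect pairing into degree $2p-2$. Put $s=2p-2-D$. Multiplication by $F$ on this algebra in degree $j$ is dual to multiplication by $F$ in degree $s-j$, so the Hilbert function $H$ of $\F_p[x,y]/I$ satisfies $H(j)=H(s-j)$. Let $\ell=\lceil p-t\rceil$. By the claim, $H(j)=j+1$ for $0\le j<\ell$. Also $2(\ell-1)<2(p-t)\le s$, since $k\ge2$, so these degrees are disjoint from their mirror images. Hence $\dim\F_p[x,y]/I\ge\ell(\ell+1)\ge(p-t)^2$.
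\end{proof}

Give the space $SL_3(\R)/SL_3(\Z)$ of unimodular lattices its invariant probability measure. We use the equidistribution of expanding horospheres \cite[Proposition 2.2.1]{km} in the following form: if $\theta$ is uniformly distributed on $\T^2$, then the law of $\Lambda(\eta,\theta)$ converges weakly to the invariant measure as $\eta\to0$.

\begin{thm}\label{three}
Let $S\subseteq\R^3$ be symmetric and measurable, with $\vol(S)<4\zeta(3)$. The unimodular lattices with no primitive vector in $S$ include a closed set of measure at least $(1-\tau)^2$, for every $\tau$ with $\vol(S)/(4\zeta(3))<\tau<1$. In particular, a random unimodular lattice has no primitive vector in $S$ with probability at least
\[
\Big(1-\frac{\vol(S)}{4\zeta(3)}\Big)^2.
\]
\end{thm}
\begin{proof}
For an open set $U$, let $\Omega(U)$ be the closed set of unimodular lattices with no primitive vector in $U$. Suppose first that $U$ is symmetric and elementary, with $\vol(U)<4\zeta(3)\tau$. For small $\eta$, the bases in Lemma~\ref{strips} satisfy $\sum_a|G_a|<2\tau$ and $|G_a|<\tau$. By adding strips with empty base, we may assume there are at least two directions.

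Fix such an $\eta$. For large $p$ the directions remain nonparallel modulo $p$, and Lemma~\ref{plane} applies to $B_a=\{b \mid b/p\in G_a\}$ with $t=\tau p$. So at least $(1-\tau)^2p^2$ points of $p^{-1}\Z^2/\Z^2$ lie in no strip. The complement of the strips is Jordan measurable, so letting $p\to\infty$ shows that its area is at least $(1-\tau)^2$. Now let $\eta\to0$. Since $\Omega(U)$ is closed, weak convergence shows that it has measure at least $(1-\tau)^2$.

In general, choose a symmetric open set $U\supseteq S$ with $\vol(U)<4\zeta(3)\tau$, and write it as an increasing union of symmetric elementary sets $U_j$. Then $\Omega(U)$ is the decreasing intersection of the $\Omega(U_j)$, so it satisfies the same bound.
\end{proof}

\end{document}
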